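# Anisotropic two-dimensional Heisenberg–Ising model by infrared and causality bounds

Claude

*Autonomous unpublished manuscript*

## Abstract

The $S=1/2$ square-lattice antiferromagnet is studied for a small ratio $\alpha=J_y/J_x$ of the couplings and an easy-axis anisotropy $\Delta$. The interchain correlation is first bounded from below with a chain mean-field state. The part of it carried by fluctuations is then bounded from above by combining reflection positivity with the finite speed of propagation. It is proved that for every $\Delta>1$ the exact ground state has antiferromagnetic long-range order down to the one-dimensional limit. The anisotropy may even be sent to zero together with $\alpha$. The limit of the staggered magnetization as $\alpha\to0$ is determined exactly. Order at $\Delta=1$ is not proved.

## I. INTRODUCTION

For the $S=1/2$ Heisenberg antiferromagnet on the square lattice, numerical work gives a staggered magnetization of about $0.307$. Proofs of order have been much slower to come. The infrared bound of Dyson, Lieb and Simon [1] settles $S\ge1$ [2,3]. For $S=1/2$ it long gave order only with a sizable exchange anisotropy, $0\le\Delta\le0.22$ or $\Delta\ge1.47$ [4]. Recently Chadha, Wang, Nosov, Scheer and Khalaf [5] reached a set of values in $0\le\Delta\le2$, including $\Delta=1$, with a computer-assisted proof. These square-lattice results all assume equal couplings in the two directions.

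The isotropic chain has no long-range order. For $\Delta>1$ the chain is ordered, with a moment that vanishes faster than any power as $\Delta\to1$ [6,7].

The two cases are connected by

$$
\mathcal H=\sum_{\mathbf r}\sum_{a=1}^{3}\Big(\Delta_a\,S^a_{\mathbf r}S^a_{\mathbf r+\hat x}+\alpha D_a\,S^a_{\mathbf r}S^a_{\mathbf r+\hat y}\Big),\qquad 0<\alpha\le1, \tag{1}
$$

where $(\Delta_a)=(1,1,\Delta)$ and $(D_a)=(1,1,D)$. We take $1\le\Delta,D\le2$; larger values only change the constants. The choice $D=1$ is isotropic interchain exchange, and $D=\Delta$ is the usual XXZ model.

For $\Delta=D=1$, Parola, Sorella and Zhong [8] proposed a disordered phase at small $\alpha$. Miyazaki, Yoshioka and Ogata [9] optimized a Gutzwiller-projected Schwinger-boson state and found it ordered for all $\alpha$. Its moment tends to about $0.12$ as $\alpha\to0$, which they regarded as a defect of the trial state. Scaling arguments and series expansions [10], chain mean-field theory [11] and quantum Monte Carlo calculations [12] also support order for every $\alpha>0$.

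None of this is a proof, and the standard rigorous methods fail at small $\alpha$. The infrared bound on the fluctuations diverges as $\ln(1/\alpha)$, and expansions about the Ising limit [13] need large $\Delta$. We know of no proof of order for weakly coupled $S=1/2$ chains with $\Delta$ close to 1.

In this paper we give one. We work on an $L\times L$ torus with $L$ even and $N=L^2$, and $\langle\cdots\rangle$ is the uniform average over the ground states. We put

$$
n^a_{\mathbf r}=(-1)^{x+y}S^a_{\mathbf r},\qquad m_a^2=\frac1{N^2}\Big\langle\Big(\sum_{\mathbf r}n^a_{\mathbf r}\Big)^2\Big\rangle,\qquad \ell=\ln\frac1\alpha .
$$

Let $m_0(\Delta)$ be the spontaneous staggered magnetization of one chain. We show that there are absolute constants $C$ and $\alpha_0>0$ such that, for $\alpha<\alpha_0$,

$$
\liminf_{L\to\infty}m_3^2\ \ge\ m_0(\Delta)^2-C\,\frac{(\ln\ell)^{3/2}}{\sqrt\ell}. \tag{2}
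$$

This has three consequences.

1. For each $\Delta>1$ the ground state has Néel order for all sufficiently small $\alpha>0$.
2. With Baxter's formula for the chain, order holds for small $\alpha$ whenever
$$
\cosh\frac{\pi^2}{\ln\ln(1/\alpha)}\le\Delta\le2 . \tag{3}
$$
The ordered region therefore reaches the isotropic one-dimensional point $\alpha=0$, $\Delta=D=1$.
3. The bound is asymptotically exact: $m_3\to m_0(\Delta)$ and $m_1,m_2\to0$ as $\alpha\to0$.

These statements concern the true ground state rather than a trial state. They fall short of the full claim of Ref. [9], because they do not give order at $\Delta=1$ exactly.

In section II we obtain two energy inequalities from the chain mean-field state. In section III we bound the structure factor. In section IV these bounds are combined to prove the statements above, and section V discusses what remains open.

## II. Chain Mean Field Solution

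Let $\mathcal H_y$ be the Hamiltonian of the chain in row $y$. Let $Le_L(h)$ be the lowest eigenvalue of $\mathcal H_0-h\sum_xn^3_{x,0}$, and $e(h)=\lim_{L\to\infty}e_L(h)$. These functions are even and concave in $h$. We define

$$
m_0=\lim_{h\downarrow0}\frac{e(0)-e(h)}h . \tag{4}
$$

An infinite-chain state of period two with energy density $e(0)$ and staggered moment $\mu$ gives $e(h)\le e(0)-h\mu$. Hence $m_0\ge\mu$.

Aizenman, Duminil-Copin and Warzel [7] proved that for every $\Delta>1$ the chain has such a ground state with $\mu>0$. This is all we need for consequence 1. For Eq. (3) we also use the exact value [6],

$$
\mu=\frac12\prod_{j\ge1}\tanh^2j\lambda=\frac12\Big(\sum_{j\in\mathbb Z}(-1)^je^{-2\lambda j^2}\Big)^2,\qquad \Delta=\cosh\lambda .
$$

The product shows that $\mu$ increases with $\lambda$. Poisson summation turns the sum into $\sqrt{\pi/2\lambda}\,\sum_je^{-\pi^2(j+1/2)^2/2\lambda}$. Keeping the two largest terms, we get

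$$
\mu\ge\frac\pi\lambda\,e^{-\pi^2/4\lambda}. \tag{5}
$$

We now write the ground-state energy of Eq. (1) as

$$
\frac{E_0}N=e_L(0)+\varepsilon-\alpha V,\qquad
\varepsilon=\frac{\langle\mathcal H_0\rangle}L-e_L(0),\qquad
V=\sum_aD_a\langle n^a_{\mathbf 0}n^a_{\hat y}\rangle . \tag{6}
$$

Here $\varepsilon\ge0$ is the energy per site that a chain pays for being coupled. The norm of a bond operator is at most 1 along $x$ and at most $\alpha$ along $y$, so $|V|\le1$.

As a trial state we put on each even row the uniform mixture of the chain ground states in the field $h\ge0$. On each odd row we put the same state rotated by $\pi$ about axis 1. The averages of $S^1$ and $S^2$ vanish by symmetry, and the average $\mu_x$ of $n^3_{x,y}$ does not depend on $y$. With $\bar\mu=L^{-1}\sum_x\mu_x$, the variational principle gives

$$
\frac{E_0}N\le e_L(h)+h\bar\mu-\frac{\alpha D}L\sum_x\mu_x^2\le e_L(0)+\frac h2-\alpha D\bar\mu^2 . \tag{7}
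$$

At $h=0$, comparison with Eq. (6) yields

$$
\varepsilon\le\alpha V\le\alpha . \tag{8}
$$

For $h>0$ the chain energy $e_L(h)+h\bar\mu$ is at least $e_L(0)$, so $\bar\mu\ge[e_L(0)-e_L(h)]/h$. We use $\varepsilon\ge0$ in Eqs. (6) and (7), and let first $L\to\infty$ and then $h\to0$. The result is

$$
\liminf_{L\to\infty}V\ge Dm_0^2 . \tag{9}
$$

Equation (9) concerns neighboring sites only. It remains to show that almost all of $V$ comes from the Bragg peak.

## III. Infrared and causality bounds

From here on $C$ and $c$ denote positive constants independent of $L,\alpha,\Delta$ and $D$. For $\mathbf k=(q,p)\in(-\pi,\pi]^2$ let $n^a_{\mathbf k}=N^{-1/2}\sum_{\mathbf r}e^{-i\mathbf k\cdot\mathbf r}n^a_{\mathbf r}$. The Néel point is then $\mathbf k=0$. We introduce the spectral measure, the structure factor, and the structure factor of a single row:

$$
\nu^a_{\mathbf k}(dE)=\big\langle n^a_{-\mathbf k}\,\delta(\mathcal H-E_0-E)\,n^a_{\mathbf k}\big\rangle\,dE,\qquad
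g^a(\mathbf k)=\int\nu^a_{\mathbf k}(dE),\qquad
f^a(q)=\frac1L\sum_pg^a(q,p).
$$

Inversion symmetry gives $\nu^a_{\mathbf k}=\nu^a_{-\mathbf k}$. We also have $g^a(0)=Nm_a^2$ and $N^{-1}\sum_{\mathbf k}g^a(\mathbf k)=1/4$.

We use Gaussian domination [1,3,14] in the following form. For every real field $b_{\mathbf r}$ of zero mean and of any size,

$$
\mathcal H-\sum_{\mathbf r}b_{\mathbf r}n^a_{\mathbf r}\ \ge\ E_0-\frac12\sum_{\mathbf k\ne0}\frac{|b_{\mathbf k}|^2}{w_a(\mathbf k)}, \tag{10}
$$

where $b_{\mathbf k}$ is the unitary Fourier transform and

$$
w_a(\mathbf k)=2\Delta_a(1-\cos q)+2\alpha D_a(1-\cos p)\ge\frac4{\pi^2}(q^2+\alpha p^2).
$$

The same inequality holds for one chain, with $E_0$ replaced by $Le_L(0)$ and $w_a=2\Delta_a(1-\cos q)$.

Expanding Eq. (10) to second order in $b$ shows that for $\mathbf k\ne0$ there is no weight at $E=0$, and that

$$
\int\frac{\nu^a_{\mathbf k}(dE)}E\le\frac1{2w_a(\mathbf k)}\le\frac{\pi^2}{8(q^2+\alpha p^2)} . \tag{11}
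$$

The first moment equals $\frac12\langle[n^a_{-\mathbf k},[\mathcal H,n^a_{\mathbf k}]]\rangle$. The part of $n^a_{\mathbf k}$ on one bond has norm at most $N^{-1/2}$. Each of the $2N$ bonds therefore contributes at most $4/N$ to the norm of the double commutator, and

$$
\int E\,\nu^a_{\mathbf k}(dE)\le4 . \tag{12}
$$

The Schwarz inequality gives the usual infrared bound,

$$
g^a(\mathbf k)\le\frac{\pi}{\sqrt{2(q^2+\alpha p^2)}} . \tag{13}
$$

For $|q|\gg\sqrt\alpha$, Eq. (13) allows $f^a(q)\sim1/|q|$, the behavior of a free massless mode in one dimension. We now show that $|q|f^a(q)$ must in fact tend to zero. The reason is that such a mode at one wave number forces a comparable weight into every higher octave of frequency, whereas a spin has total weight $1/4$.

We drop the index $a$. For $0<\omega\le1$ define

$$
G(\mathbf k,\omega)=\int\frac{2E}{E^2+\omega^2}\,\nu_{\mathbf k}(dE)\ge0,\qquad
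F(q,\omega)=\frac1L\sum_pG(\mathbf k,\omega).
$$

We first bound $F$ from below. For $\omega\ge|q|>0$, the Schwarz inequality with Eqs. (11) and (12) gives

$$
g(\mathbf k)^2\le G(\mathbf k,\omega)\int\frac{E^2+\omega^2}{2E}\,\nu_{\mathbf k}(dE)
\le G(\mathbf k,\omega)\Big(2+\frac{\pi^2\omega^2}{16q^2}\Big)\le\frac{3\omega^2}{q^2}\,G(\mathbf k,\omega).
$$

We average over $p$ and use convexity of the square:

$$
\omega^2F(q,\omega)\ge\tfrac13\,q^2f(q)^2 . \tag{14}
$$

Next we bound $F$ from above in real space. We have $F(q,\omega)=\sum_xe^{-iqx}R(x,\omega)$, where

$$
R(x,\omega)=\frac1N\sum_{\mathbf k}e^{iqx}G(\mathbf k,\omega)=i\int_0^\infty e^{-\omega t}\,\big\langle[n_{x,0}(t),n_{0,0}]\big\rangle\,dt . \tag{15}
$$

The second form follows from $\int_0^\infty e^{-\omega t}\sin Et\,dt=E/(E^2+\omega^2)$. Since $G\ge0$, the first form gives

$$
|R(x,\omega)|\le R(0,\omega),\qquad \int_0^\infty R(0,\omega)\,d\omega\le\frac\pi4 . \tag{16}
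$$

The commutator in Eq. (15) has norm at most $1/2$. By the Lieb–Robinson bound [15] its norm is also at most $Ce^{vt-|x|}$. Here $|x|$ is the distance on the ring, and $v$ is an absolute constant because the couplings are bounded. Splitting the time integral at $t=|x|/2v$, we find

$$
|R(x,\omega)|\le C|x|\,e^{-|x|/2}+\frac1{2\omega}e^{-\omega|x|/2v}\le\frac C\omega\,e^{-c\omega|x|}. \tag{17}
$$

Let $s\ge1$. We use Eq. (16) for the at most $3s/\omega$ sites with $|x|\le s/\omega$, and Eq. (17) for the others. Then

$$
\omega^2F(q,\omega)\le3s\,\omega R(0,\omega)+Ce^{-cs}. \tag{18}
$$

We combine Eqs. (14) and (18), divide by $\omega$, and integrate over $|q|\le\omega\le1$. By Eq. (16),

$$
\Big(\tfrac13q^2f(q)^2-Ce^{-cs}\Big)\ln\frac1{|q|}\le\frac{3\pi s}4 .
$$

The choice $s=1+c^{-1}\ln\ln(1/|q|)$ gives

$$
f^a(q)\le\frac C{|q|}\left(\frac{\ln\ln(1/|q|)}{\ln(1/|q|)}\right)^{1/2},\qquad0<|q|\le\frac1{20}. \tag{19}
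$$

This holds uniformly in $L$ and $\alpha$. The use of the Lieb–Robinson bound to localize a spectral integral is borrowed from the proofs of exponential clustering [16], although no gap is assumed here.

## IV. Results

### A. Ground state

In momentum space the interchain correlation reads

$$
V=\sum_aD_am_a^2+\sum_aD_a\,\frac1N\sum_{\mathbf k\ne0}g^a(\mathbf k)\cos p . \tag{20}
$$

We divide the last sum at

$$
q_1=\sqrt\alpha/\ell,\qquad q_2=\ell\sqrt\alpha ,
$$

and take $\alpha$ small enough that $\ell\ge3$ and $q_2\le1/20$.

**Long waves, $|q|\le q_1$.** We use Eq. (13). Its singularity is integrable in two dimensions, so the upper bound converges to an integral as $L\to\infty$. With $q=\sqrt\alpha\,u$, this part is at most

$$
C\int_0^{1/\ell}du\int_0^\pi\frac{dp}{\sqrt{u^2+p^2}}\le C\,\frac{\ln\ell}\ell . \tag{21}
$$

**Intermediate waves, $q_1<|q|\le q_2$.** We bound $\cos p$ by 1 and use Eq. (19). In this range $\ln(1/|q|)$ differs from $\ell/2$ by at most $\ln\ell$. As $L\to\infty$ this part is at most

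$$
C\Big(\frac{\ln\ell}\ell\Big)^{1/2}\int_{q_1}^{q_2}\frac{dq}q\le C\,\frac{(\ln\ell)^{3/2}}{\sqrt\ell}. \tag{22}
$$

**Short waves, $|q|>q_2$.** This region produces the divergence in the usual argument. We avoid it by keeping the factor $\cos p$. A chain cannot follow the short waves of its neighbor without paying energy, and Eq. (8) limits that energy.

Let $P_{xx'}$ be the real orthogonal projection onto the wave numbers $|q|>q_2$ on the ring, and define

$$
b_x=\sum_{x'}P_{xx'}\,n^a_{x',1}.
$$

The part of Eq. (20) in question is

$$
V^a_>\equiv\frac1N\sum_{|q|>q_2}\sum_pg^a(\mathbf k)\cos p=\frac1L\sum_x\langle b_x\,n^a_{x,0}\rangle .
$$

For fixed $a$ the $b_x$ are Hermitian operators acting on row 1. They commute with each other and with all operators of row 0. In each of their joint eigenspaces they form a real field that contains only the wave numbers $|q|>q_2$, and $\sum_xb_x^2\le\sum_x(n^a_{x,1})^2=L/4$.

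We apply the one-chain version of Eq. (10) to row 0 in each eigenspace. For every $t>0$ this gives the operator inequality

$$
\mathcal H_0-t\sum_xb_x\,n^a_{x,0}\ \ge\ Le_L(0)-\frac{\pi^2t^2L}{32\,q_2^2}.
$$

Its average in the two-dimensional ground state is $\varepsilon-tV^a_>\ge-\pi^2t^2/32q_2^2$. We optimize over $t$ and use Eq. (8):

$$
V^a_>\le\frac\pi{q_2}\sqrt{\frac\varepsilon8}\le\frac\pi{\sqrt8\,\ell}. \tag{23}
$$

Inserting Eqs. (9) and (21)–(23) into Eq. (20), we arrive at

$$
\liminf_{L\to\infty}\big(m_1^2+m_2^2+Dm_3^2\big)\ge Dm_0^2-C\,\frac{(\ln\ell)^{3/2}}{\sqrt\ell}. \tag{24}
$$

This already proves long-range order for $\Delta>1$ and small $\alpha$.

### B. Staggered magnetization

We first show that the order points along axis 3. We have $m_1=m_2$ by symmetry, and we bound $m_1$ with the uncertainty argument of Pitaevskii and Stringari and of Shastry [17].

Let $\mathbf Q=(\pi,\pi)$. The operator $U_{\mathbf k}=n^3_{\mathbf k+\mathbf Q}$ is the Fourier transform of $S^3_{\mathbf r}$. Every bond conserves its own total $S^3$. The estimate that led to Eq. (12) therefore improves to

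$$
\int E\,\nu^3_{\mathbf k+\mathbf Q}(dE)\le\tfrac12(q^2+4\alpha).
$$

For $|q|\le\pi/2$ we have $w_3(\mathbf k+\mathbf Q)\ge2$, so Eq. (11) gives

$$
g^3(\mathbf k+\mathbf Q)\le\sqrt{(q^2+\alpha)/2}. \tag{25}
$$

Now let $A=N^{-1}\sum_{\mathbf r}n^1_{\mathbf r}$. Then $[U_{\mathbf k},n^2_{-\mathbf k}]=-iA$, and hence

$$
m_1^2=\big|\langle A\,[U_{\mathbf k},n^2_{-\mathbf k}]\rangle\big| .
$$

The operator $A$ has norm $1/2$. Its commutators with $U_{\mathbf k}$ and $n^2_{\mathbf k}$ have norm at most $N^{-1/2}/2$. The Schwarz inequality, applied to each of the two terms, gives

$$
m_1^2\le\Big(\sqrt{g^3(\mathbf k+\mathbf Q)}+N^{-1/2}\Big)\Big(\sqrt{g^2(\mathbf k)}+N^{-1/2}\Big).
$$

For large $N$, Eq. (25) then implies

$$
g^2(\mathbf k)+\frac1N\ge\frac{m_1^4}{8\sqrt{q^2+\alpha}}\qquad(|q|\le\pi/2).
$$

We sum over these $\mathbf k$ and use $N^{-1}\sum_{\mathbf k}g^2(\mathbf k)=1/4$ and $\operatorname{arsinh}(\pi/2\sqrt\alpha)\ge\ell/2$. The result is

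$$
\limsup_{L\to\infty}m_1^2\le\sqrt{4\pi/\ell}. \tag{26}
$$

Equations (24) and (26) prove Eq. (2).

To obtain Eq. (3), take $\lambda\ge\pi^2/\ln\ell$. Equation (5) and the monotonicity of $\mu$ give

$$
m_0^2\ge\mu^2\ge\frac{(\ln\ell)^2}{\pi^2\sqrt\ell}.
$$

The error term in Eq. (2) is smaller than this by a factor $C/\sqrt{\ln\ell}$. Thus $\liminf_Lm_3^2\ge\mu^2/2>0$ throughout the region (3), once $\alpha$ is below an absolute constant.

Finally we prove the matching upper bound, using the trial state of Kaplan, Horsch and von der Linden [18]. Let $M=\sum_{\mathbf r}n^3_{\mathbf r}$, and suppose $m_3>0$. The rotation by $\pi$ about axis 1 commutes with $\mathcal H$ and reverses $M$. We can therefore choose a ground state $\psi$ that is an eigenvector of this rotation and satisfies $\|M\psi\|\ge Nm_3$. The state

$$
\Psi=\frac1{\sqrt2}\Big(\psi+\frac{M\psi}{\|M\psi\|}\Big)
$$

is normalized, and the average of $M$ in it is $\|M\psi\|$. By the norm estimate behind Eq. (12), its energy is at most $E_0+2N/\|M\psi\|^2$.

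We also have $\mathcal H-hM\ge N[e_L(h)-\alpha]$, and $E_0\le Ne_L(0)$ by Eq. (7). Evaluating $\mathcal H-hM$ in $\Psi$ gives

$$
hm_3\le e_L(0)-e_L(h)+\alpha+\frac2{N^2m_3^2}.
$$

With $h=\sqrt\alpha$ we obtain

$$
\limsup_{L\to\infty}m_3\le\frac{e(0)-e(\sqrt\alpha)}{\sqrt\alpha}+\sqrt\alpha . \tag{27}
$$

By Eq. (4) the right-hand side tends to $m_0$ as $\alpha\to0$. Equations (2), (26) and (27) show that the staggered magnetization tends to the single-chain value.

## V. DISCUSSIONS

We have shown that an arbitrarily small easy-axis anisotropy leaves no disordered phase next to the one-dimensional limit. This is not automatic. The decoupled system has a macroscopically degenerate set of ground states, and the interchain exchange flips spins on every chain. For $\Delta$ near 1 the ordered chain is also far from a product state.

The logarithmic divergence of the usual infrared estimate is removed in two steps. Equation (23) disposes of the wave numbers well above $\sqrt\alpha$. Equation (19) shows that the remaining window around $\sqrt\alpha$ carries a vanishing weight. Neither step uses a spectral gap, and the chain enters only through the number $m_0$.

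The derivation of Eq. (24) does not use rotation symmetry about axis 3. With different constants, it holds for any three couplings $\Delta_a$ between 1 and 2. For isotropic interchain exchange it therefore gives order at small $\alpha$ whenever the chain is ordered along one of the axes. According to the Baxter–Kelland formula [19], this is so whenever the largest of the three couplings is unique.

At $\Delta=D=1$ the three $m_a$ are equal. Equation (26) then shows that the magnetization tends to zero with $\alpha$. This confirms the judgment in Ref. [9] that its finite limiting moment is a property of the trial state.

Our lower bound gives nothing at that point, because $m_0=0$. Chain mean-field theory predicts a squared moment of order $\alpha$ there, up to logarithms [11,12], which is far below the error term in Eq. (2). For the same reason Eq. (3) should be read as a sufficient condition and not as a phase boundary. The threshold in $\alpha$ that it gives is extremely small.

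In conclusion, Néel order of the exact $S=1/2$ ground state persists down to the one-dimensional limit for every $\Delta>1$, and in a region that extends to the isotropic chain. A proof of order for all $\alpha>0$ at $\Delta=1$ is still lacking.
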